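\documentclass{amsart}
\usepackage{amssymb, latexsym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Asymptotic completeness for a particle in a Bose gas]
{Asymptotic completeness for a particle interacting with a Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a classical particle coupled to a Bose gas in the Bogoliubov limit, in dimension $d\geqslant 3$. We prove that every solution of finite energy converges in the energy norm to the sum of a free wave and a traveling wave whose speed is at most the speed of sound. The coupling can be arbitrarily strong, under a condition on the Fourier zeros of the potential which is automatic for compactly supported potentials. An example shows that this condition cannot be dropped.
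\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\subsection{Background and results obtained}
The subject of this paper is the system
\begin{equation}\label{system}
\begin{cases}
i\partial_t\beta=-\Delta\beta+\Re\beta+\sqrt{\rho_0}\,W(X(t)-x),\\
\dot X(t)=P(t),\\
\dot P(t)=\sqrt{\rho_0}\displaystyle\int_{\R^d}\nabla_x\big[W(X(t)-x)\big]\,\Re\beta(t,x)\,dx .
\end{cases}
\end{equation}
It is the Bogoliubov limit of a model of J. Fr\"ohlich, Z. Gang and A. Soffer \cite{FGS} for a heavy particle, located at $X(t)\in\R^d$, that moves through a condensate. The field $\beta$ is the fluctuation of the condensate, $W$ is a real interaction potential, and $\rho_0>0$ measures the coupling. The speed of sound is $1$. For each velocity $v$ with $|v|\leqslant1$ there is a traveling wave $X=vt$, $\beta=\beta_v(x-vt)$, while a faster particle loses energy by Cherenkov radiation. The natural question is whether every solution settles down to a traveling wave.

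The known answers are perturbative. In dimension three, D. Egli, J. Fr\"ohlich, Z. Gang, A. Shao and I. M. Sigal \cite{E} proved that subsonic traveling waves are asymptotically stable under small localized perturbations, when $W$ is radial and $\widehat W$ has no zero. Fr\"ohlich and Gang proved convergence to a traveling wave for weak coupling and small localized fields, first for subsonic initial speeds \cite{FG1}, then for $1.1\leqslant|P(0)|\leqslant10$ when $W=(-\Delta)^nV$ with $n\geqslant3/4$ \cite{FG2}. T. L\'eger \cite{L} was able to treat every initial velocity. He proved that $P(t)$ converges, and that $\beta$ approaches a traveling wave in $L^\infty$, assuming that $d=5$, that $n>1/4$, and that $\rho_0$, $W$ and the localized initial field are small. A related Schr\"odinger model was studied near its solitons by A. Komech and E. Kopylova \cite{KK}.

Results for large data are available for a relativistic particle coupled to the wave equation, where the particle is always slower than the waves. A. Komech and H. Spohn \cite{KS}, building on \cite{KSK}, proved local convergence to solitons under the Wiener condition $\widehat W\neq0$. Scattering in the energy norm was obtained for weak coupling in \cite{IKS}.
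\\

We answer the question for \eqref{system} in all dimensions $d\geqslant3$ and for all data of finite energy. Here is a special case of our result; the full statement is Theorem \ref{main}.

\begin{theorem}\label{mainheur}
Let $d\geqslant3$, let $W\in C_c^\infty(\R^d)$ satisfy $\int W\neq0$, and let $\rho_0>0$. For every solution of \eqref{system} with finite energy, $P(t)$ converges to a limit $P_\infty$ with $|P_\infty|\leqslant1$, and
\[
\beta(t)=\beta_{P_\infty}(\cdot-X(t))+\text{a free wave}+o(1)\qquad(t\to+\infty)
\]
in the energy norm.
\end{theorem}

\subsection{Difficulties of the problem}
Without a small parameter we cannot derive an effective equation for the particle, as is done in \cite{FG2,L}. What remains is the fact that only a finite amount of energy can be radiated. In \cite{KSK,KS} this is exploited through the Li\'enard--Wiechert formula, which shows that an accelerated particle must radiate. No such formula is available here, since the field is dispersive and the particle can overtake its own radiation. We therefore have to classify the trajectories that do not radiate by other means.

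\subsection{Space dimensions three and four}
To estimate the energy that stays attached to the particle we use the double Duhamel trick, as in T. Tao's paper \cite{Tao}. The resulting integral converges when the kernel decays faster than $t^{-2}$. The dispersive rate $t^{-d/2}$ gives this only for $d\geqslant5$; the same obstruction is behind the choice $d=5$ in \cite{L}. However, the kernel is as large as $t^{-d/2}$ only outside the sound cone. When $d=3$ and $\widehat W(0)\neq0$, it is enough to know that
\[
|X(t)-X(s)|\leqslant|t-s|+C\langle t-s\rangle^{\gamma}\qquad\text{for some }\gamma<3/5 .
\]
We prove this for every $\gamma>1/2$. This is the longest part of the paper.

\subsection{Strategy of the proof}
\subsubsection*{Step 1: Trajectories that do not radiate}
Every limit of time translates of $X$ annihilates free waves (Section \ref{setup}). In Section \ref{rigidity} we deduce that one of these limits is a straight line. The scheme is that of the rigidity theorems for nonradiative waves, see for instance \cite{DKM}. Our proof continues the free waves to complex frequencies, in the spirit of \cite{SU}, and concentrates them at an extreme point of the trajectory.

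\subsubsection*{Step 2: A bound on supersonic motion}
In Section \ref{speed} we show that a long supersonic stretch of trajectory contains many short supersonic stretches with controlled surroundings. In Section \ref{keyproof} we show that each of them radiates, either because it is not straight or by the Cherenkov effect. This limits their number.

\subsubsection*{Step 3: Convergence}
In Section \ref{scattering} the first two steps give strong convergence along a sequence of times. As in \cite{KS}, the fact that traveling waves minimize the energy at fixed momentum extends this to all times.

\subsection{Notations and main result}
\begin{itemize}
\item $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, and $\check f$ is the inverse transform. We write $\langle\xi\rangle=\sqrt{1+|\xi|^2}$, $\omega(\xi)=|\xi|\langle\xi\rangle$, and $\omega(r)=r\langle r\rangle$ for $r\in\R$.
\item The energy space is $\mathcal E=\{\Re\beta\in H^1,\ \Im\beta\in\dot H^1\}$, with $\|\beta\|_{\mathcal E}^2=\|\nabla\beta\|_2^2+\|\Re\beta\|_2^2$. The flow of $i\partial_t\beta=-\Delta\beta+\Re\beta$ is denoted $\mathcal U(t)$.
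\item For $|v|\leqslant 1$, $\beta_v\in\mathcal E$ is the solution of $-iv\cdot\nabla\beta_v=-\Delta\beta_v+\Re\beta_v+\sqrt{\rho_0}\,W(-x)$.
\item For an amplitude $A$ we set $\phi_A(t,x)=\int A(\xi)e^{i(t\omega(\xi)-x\cdot\xi)}d\xi$.
\item $\varphi$ is a real even Schwartz function on $\R$, with $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi=0$ outside $[-2,2]$. We put $\varphi_r(t)=r\varphi(rt)$.
\item Constants may depend on $d$, $W$, $\rho_0$ and the solution.
\end{itemize}

\begin{theorem}\label{main}
Let $d\geqslant3$ and $W=(-\Delta)^nV$, where $n\geqslant0$ is real and $V$ is a real Schwartz function with $\widehat V(0)\neq0$. There is $\rho_*=\rho_*(W)>0$ with the following property. Assume one of the two conditions:
\begin{enumerate}
\item[(a)] for every unit vector $\theta$, the zeros $r>0$ of $r\mapsto\widehat V(r\theta)$ satisfy $\sum r^{-2}<\infty$;
\item[(b)] $\rho_0<\rho_*$.
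\end{enumerate}
Then for all initial data $(X_0,P_0,\beta_0)\in\R^d\times\R^d\times\mathcal E$ there are $P_\infty\in\R^d$ with $|P_\infty|\leqslant1$ and $\beta_+\in\mathcal E$ such that, as $t\to+\infty$,
\begin{gather}
P(t)\longrightarrow P_\infty,\qquad
\big\|\beta(t)-\beta_{P_\infty}(\cdot-X(t))-\mathcal U(t)\beta_+\big\|_{\mathcal E}\longrightarrow0,\label{conclE}\\
\big\|\beta(t)-\beta_{P_\infty}(\cdot-X(t))-\mathcal U(t)\beta_0\big\|_{L^\infty}\longrightarrow0.\label{conclinf}
\end{gather}
\end{theorem}

\begin{remark}
Condition (a) follows from the Wiener condition. It also holds for all compactly supported $V$, since $\widehat V(r\theta)$ is then entire of exponential type and has $O(R)$ zeros in $[0,R]$. This gives Theorem \ref{mainheur}.
\end{remark}

\begin{remark}
If $\mathcal U(t)\beta_0\to0$ in $L^\infty$, as is the case for the data of \cite{L}, then \eqref{conclinf} is the conclusion of that paper. We take $V$ to be Schwartz, whereas \cite{L} uses finitely many derivatives and moments. The works \cite{E,FG2,L} also give rates of convergence for their data; we do not obtain rates in \eqref{conclE}.
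\end{remark}

The exponent $2$ in (a) cannot be increased. The obstruction is an analogue of the self-oscillations of an extended charge found by D. Bohm and M. Weinstein \cite{BW}.

\begin{proposition}\label{counter}
Let $d\geqslant3$. There are $\rho_0>0$ and a real radial Schwartz function $W$, whose Fourier transform vanishes exactly on a sequence of spheres of radii $r_j\sim\sqrt j$, such that \eqref{system} has a solution of finite energy in which the particle moves on a circle at constant nonzero speed.
\end{proposition}

\section{Set-up}\label{setup}
\subsection{Preliminaries}
Let
\[
z=(2\pi)^{-d/2}\big(\langle\xi\rangle\widehat{\Re\beta}+i|\xi|\widehat{\Im\beta}\big),\qquad
g=(2\pi)^{-d/2}\sqrt{\rho_0}\,|\xi|^{1+2n}\,\overline{\widehat V}.
\]
The map $\beta\mapsto z$ is a real-linear isometry of $\mathcal E$ onto $L^2$. It turns $\mathcal U(t)$ into $e^{-it\omega}$ and \eqref{system} into
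\begin{equation}\label{systembis}
i\partial_tz=\omega z+ge^{-iX\cdot\xi},\qquad \dot X=P,\qquad
\dot P=\Im\int\frac{\xi}{\omega}\,\bar g\,e^{iX\cdot\xi}z\,d\xi .
\end{equation}
For the unknowns $X$, $P$ and $\tilde z(t)=e^{it\omega}z(t)$ this is a locally Lipschitz ODE in $\R^{2d}\times L^2$. Differentiation shows that
\[
\mathcal H=\frac{|P|^2}2+\frac{\|z\|_2^2}2+\Re\int\frac{\bar g}{\omega}e^{iX\cdot\xi}z\,d\xi,
\qquad \Pi=P+\frac12\int\frac\xi\omega|z|^2d\xi
\]
are conserved. Since $g/\omega\in L^2$, solutions are global, and $P$, $\dot P$, $\|z\|_2$ are bounded (see also \cite{E}). The profile $\beta_v$ corresponds to
\[
S_v=-\frac{g}{\omega-v\cdot\xi},\qquad|v|\leqslant1 .
\]
If $\vartheta$ is the angle between $\xi$ and $v$, then $\omega-v\cdot\xi\gtrsim|\xi|(\vartheta^2+|\xi|^2)$ near the origin. Hence $S_v\in L^2$ for $d\geqslant3$.

From now on we fix a solution, and $r_0>0$ such that $\widehat V\neq0$ on $\{|\xi|\leqslant r_0\}$.

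\subsection{The radiation field and the limiting trajectories}
For $f\in C_c^\infty(\R^d\setminus\{0\})$, Duhamel's formula gives
\[
\int f\,(\tilde z(T)-z_0)\,d\xi=-i\int_0^T\phi_{fg}(t,X(t))\,dt .
\]
By Lemma \ref{disp} the right side converges as $T\to\infty$. So $\tilde z(T)$ has a weak limit $z_+\in L^2$, and
\begin{equation}\label{radiation}
\int_0^\infty\phi_A(t,X(t))\,dt=i\int\frac Ag\,(z_+-z_0)\,d\xi\qquad\text{for }A\in C_c^\infty(\{g\neq0\}).
\end{equation}
Write $X_s(t)=X(s+t)-X(s)$. The part of the field that is not radiated, seen from the particle, is
\begin{equation}\label{zeta}
\zeta(s):=e^{iX(s)\cdot\xi}\big(z(s)-e^{-is\omega}z_+\big)=i\int_0^\infty g\,e^{i(h\omega-X_s(h)\cdot\xi)}\,dh ,
\end{equation}
where the integral converges weakly in $L^2$.

Let $\cL$ be the set of limits in $C^1_{\rm loc}(\R)$ of sequences $X_{s_j}$ with $s_j\to+\infty$. It is nonempty, compact, and invariant under the flow $Y\mapsto Y_s$.

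\begin{lemma}
Let $\Gamma=\Re\,\phi_{\xi|g|^2/\omega}$. Every $Y\in\cL$ satisfies
\begin{gather}
\int_\R\phi_A(t,Y(t))\,dt=0\qquad\text{for all }A\in C_c^\infty(\{g\neq0\}),\label{nonrad}\\
\ddot Y(t)=\int_0^\infty\Gamma\big(h,Y(t+h)-Y(t)\big)\,dh .\label{limiteq}
\end{gather}
\end{lemma}
\begin{proof}
Apply \eqref{radiation} to $Ae^{-i(s\omega-X(s)\cdot\xi)}$. The left side becomes $\int_{-s}^\infty\phi_A(t,X_s(t))\,dt$. The right side tends to $0$ as $s\to\infty$ by Lemma \ref{disp}, because $A(z_+-z_0)/g\in L^1$. Dominated convergence gives \eqref{nonrad}. Similarly $e^{-is\omega}z_+$ contributes $o(1)$ to the force in \eqref{systembis}. Thus \eqref{zeta} yields $\dot P(s)=\int_0^\infty\Gamma(h,X_s(h))\,dh+o(1)$, and \eqref{limiteq} follows.
\end{proof}

For a compact interval $I=[s,t]\subset[0,\infty)$ we measure supersonic motion by
\[
\Delta_I=X(t)-X(s),\qquad u(I)=|\Delta_I|-|I|,\qquad D(T)=\sup_{|I|\leqslant T}u(I)\geqslant0 .
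\]
The function $u$ is subadditive under subdivision, so $D(T)\leqslant2D(\tau)T/\tau$ for $T\geqslant\tau$.

\section{Trajectories that do not radiate}\label{rigidity}
\begin{proposition}\label{rigid}
Let $Y\in\cL$ satisfy $Y(t)=vt+o(|t|)$ as $t\to\pm\infty$. Then $|v|\leqslant1$, and the line $t\mapsto vt$ belongs to $\cL$.
\end{proposition}

\begin{corollary}\label{soft}
The set $\cL$ contains a line $t\mapsto vt$ with $|v|\leqslant1$. Moreover $D(T)=o(T)$ as $T\to\infty$.
\end{corollary}
\begin{proof}
Let $|I_j|\to\infty$ and $\Delta_{I_j}/|I_j|\to\bar v$. Along a subsequence, the averages over $s\in I_j$ of the Dirac masses at $X_s$ converge to an invariant probability measure on $\cL$, for which $\dot Y(0)$ has mean $\bar v$. By Birkhoff's theorem, almost every $Y$ satisfies the hypothesis of Proposition \ref{rigid} with some $v(Y)$, and $v(Y)$ has mean $\bar v$. So $\cL$ contains a line as claimed, and $|\bar v|\leqslant1$.
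\end{proof}

In the rest of this section $Y$ is as in Proposition \ref{rigid}, and $Z(t)=Y(t)-vt$.

\subsection{Low frequencies}
\begin{lemma}
The function $Z$ is bounded.
\end{lemma}
\begin{proof}
It suffices to bound $y=\theta\cdot Z$ for unit vectors $\theta$ with $|\theta\cdot v|<1/2$. In \eqref{nonrad} take $A=A_1(|\xi|)A_2(\xi/|\xi|)$ and let $A_2$ concentrate at $\theta$. Since $\omega'\geqslant1$, the radial integral decays rapidly in $t$, uniformly for directions near $\theta$. Using also the complex conjugate, we get
\begin{equation}\label{oneD}
\int_\R\int A_1(r)\,e^{i(t\omega(r)-r\theta\cdot Y(t))}\,dr\,dt=0,\qquad A_1\in C_c^\infty\big((-r_0,r_0)\setminus\{0\}\big).
\end{equation}
The same holds for $-\theta$.

Let $\rho_\pm(\lambda)$ be the solution near $0$ of $\rho\sqrt{1-\rho^2}\mp\rho\,\theta\cdot v=\lambda$. It is holomorphic and odd, it is real for real $\lambda$, and $\rho_\pm'(0)>0$. In particular $|\Re\rho_\pm|\lesssim|\Re\lambda|$. For $s\in\R$ and small $\lambda$ put
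\[
F_s^\pm(\lambda)=\int_0^\infty e^{-\lambda t\pm\rho_\pm y(s+t)}dt\quad(\Re\lambda>0),
\]
and define $F_s^\pm$ for $\Re\lambda<0$ by the same formula with $-\int_{-\infty}^0$ in place of $\int_0^\infty$. With $\rho_\pm=-ir$, \eqref{oneD} says that the two boundary values of $F_s^\pm$ on the imaginary axis agree, as distributions, away from $0$. (The passage to the boundary is justified by two integrations by parts in $\Im\lambda$.)

Fix a small $\eps_0>0$ and suppose that
\begin{equation}\label{Mbound}
|y(s+t)|\leqslant M+\eps_0|t|\qquad\text{for all }t,
\end{equation}
with $M$ large. For each $s$ this holds with some $M$. Then $|F_s^\pm|\leqslant C/|\Re\lambda|$ for $|\lambda|<1/M$. By Lemma \ref{holo},
\[
\Phi_s(\lambda)=\sum_\pm\frac{\lambda}{\rho_\pm}\big(\lambda F_s^\pm(\lambda)-1\big)
\]
is holomorphic for $|\lambda|<1/(2M)$, with a bound independent of $s$ and $M$. For real $\lambda$,
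\[
\Phi_s(\lambda)=|\lambda|\int_{\lambda t>0}e^{-\lambda t}E_\lambda(y(s+t))\,dt,\quad
E_\lambda(y)=\sum_\pm\frac\lambda{\rho_\pm}\big(e^{\pm\rho_\pm y}-1\mp\rho_\pm y\big)\geqslant c\lambda^2y^2 .
\]
Since $y=o(|t|)$, dominated convergence gives $\Phi_s(0)=0$. Since $\Phi_s\geqslant0$ on the real axis, $\Phi_s(\lambda)=\sigma\lambda^2+O_s(\lambda^3)$. The number $\sigma$ does not depend on $s$, because $\Phi_s(\lambda)=e^{\lambda s}\Phi_0(\lambda)+O_s(\lambda^3)$ for $\lambda>0$.

Suppose that $y$ is unbounded. For $\eps<\eps_0$ let $s$ maximize $|y(s)|-\eps|s|$, and let $M=|y(s)|$. Then \eqref{Mbound} holds, and $M\to\infty$ as $\eps\to0$. As $y$ is Lipschitz, $|y(s+t)|\geqslant M/2$ for $|t|\leqslant cM$. For $\lambda=\kappa/M$ with $0<\kappa\leqslant1/4$, Cauchy's estimates give
\[
c\kappa^3\leqslant\Phi_s(\lambda)+\Phi_s(-\lambda)\leqslant2\sigma\kappa^2M^{-2}+C\kappa^4 .
\]
This is false if $\kappa$ is small and $M$ is large.
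\end{proof}

\subsection{Complex frequencies}
Choose coordinates $x=(x',x_d)$ in which $v=(v',0)$. Replacing $Y$ by a limit of its translates, we may assume that
\[
Z(0)=0,\qquad Z_d(t)\leqslant0\quad\text{for all }t .
\]
Let $\Sigma=\{0\}\cup\{\pm\omega(r):r>0,\ \widehat V(re_d)=0\}$. Call $\chi\in C_c^2(\R)$ \emph{admissible} if every point of $\Sigma\cap\operatorname{supp}\chi$ is isolated in $\Sigma$ and is a zero of $\chi$.

\begin{lemma}\label{return}
Let $\chi$ be admissible. Suppose that $k(t)=\int\chi(\nu)e^{it\nu}d\nu$ is real, and is positive outside a compact interval $I$. Then $Z$ vanishes at some point of $I$.
\end{lemma}
\begin{proof}
Let $Q(\tau)=\sqrt{\tau^2+1/4}-1/2$, so that $Q(\omega(\xi))=|\xi|^2$. Put $\mu^2=|\xi'|^2-Q(\nu+v'\cdot\xi')$. Let $G$ be either $\cosh(\mu Z_d(t))$ or $\sinh(\mu Z_d(t))/\mu$; both are entire in $\mu^2$. We claim that for all admissible $\chi$ and all $\xi'\in\R^{d-1}$,
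\begin{equation}\label{Bzero}
\int_\R\int\chi(\nu)\,e^{i(t\nu-\xi'\cdot Z'(t))}\,G\,d\nu\,dt=0 .
\end{equation}
As $Z$ is bounded, the inner integral is $O(\langle t\rangle^{-2})$, locally uniformly for $\xi'$ in a complex neighborhood of $\R^{d-1}$. So the left side is real analytic in $\xi'$.

Suppose first that $\chi\in C_c^\infty((0,\infty)\setminus\Sigma)$ and that $\xi'$ is small. Then $\mu^2<0$, and the points $\xi=(\xi',\pm|\mu|)$ satisfy $\omega(\xi)-v\cdot\xi=\nu$ and $g(\xi)\neq0$. Using $(\nu,\xi')$ as coordinates in \eqref{nonrad}, we obtain \eqref{Bzero} for small $\xi'$, hence for all $\xi'$. Complex conjugation handles negative $\nu$, and approximation handles $\chi\in C^2_c(\R\setminus\Sigma)$. Finally, cutting an admissible $\chi$ off at distance $\delta$ from a point of $\Sigma$ changes the inner integral by $O(\min(\delta^2,t^{-2}))$, whose integral is $O(\delta)$. This proves the claim.

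For $\nu\in\operatorname{supp}\chi$ and $|\xi'|\geqslant C_0$, we may take $\mu>0$, and $\mu-|\xi'|$ is bounded together with two derivatives in $\nu$. Then $\mu\chi$ is admissible, so \eqref{Bzero} also holds with $G=e^{\mu Z_d}$. Moreover
\[
\int\chi(\nu)e^{it\nu}e^{\mu Z_d}d\nu=e^{|\xi'|Z_d}\Big(k(t)+O\big(|Z_d|\langle t\rangle^{-2}\big)\Big).
\]
Multiply \eqref{Bzero} by $e^{-\eps|\xi'|}$ and integrate over $|\xi'|\geqslant C_0$. Adding the ball $|\xi'|\leqslant C_0$ to the main term costs $O(1)$ and produces the Poisson kernel:
\[
\bigg|\int\frac{k(t)\,(\eps+|Z_d|)}{\big((\eps+|Z_d|)^2+|Z'|^2\big)^{d/2}}\,dt\bigg|
\lesssim1+\int\frac{|Z_d|}{(\eps+|Z_d|)^{d-1}}\,\frac{dt}{\langle t\rangle^2}.
\]
Since $d\geqslant3$, the right side is $o(\eps^{2-d})$ as $\eps\to0$, by dominated convergence.

Suppose that $Z$ has no zero in $I$. Then $I$ contributes $O(1)$ to the left side, and the integrand is positive elsewhere. Also $0\notin I$, so $k(0)>0$, and the times $|t|\leqslant\eps$ contribute at least $c\eps^{2-d}$. This is a contradiction.
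\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
Let $\nu_0=\omega(r_0)/3$, and let
\[
k_0(t)=c\,\Big(\frac{\sin(t/4)}{t}\Big)^4+c\,\Big(\frac{\sin((t-\pi)/4)}{t-\pi}\Big)^4,
\]
with $c$ such that $\int k_0=1$. Then $k_0\sim\langle t\rangle^{-4}$, and $\widehat{k_0}$ is $C^2$ and supported in $[-1,1]$.
\\

\underline{Case (a).} The positive elements $\nu_1<\nu_2<\cdots$ of $\Sigma$ satisfy $\sum1/\nu_j<\infty$. Let $I$ be any compact interval with nonempty interior. There is a real smooth $k_1$, supported in the interior of $I$, with $\int k_1=1$ and $\widehat{k_1}(\pm\nu_j)=0$ for all $j$. Indeed, convolve a bump function with the uniform probability densities on $[-\pi/\nu_j,\pi/\nu_j]$ for all $j\geqslant j_0$, with $j_0$ large, and apply $\prod_{j<j_0}(1+\nu_j^{-2}\partial_t^2)$. For $B$ large, $k=\nu_0k_0(\nu_0\,\cdot)-k_1*\varphi_B$ satisfies the hypotheses of Lemma \ref{return}. So $Z$ has a zero in every interval, and $Z\equiv0$.
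\\

\underline{Case (b).} The function $k_0-\varphi$ is positive outside a fixed interval. Applying Lemma \ref{return} to $(k_0-\varphi)(\nu_0(t-t_*))$ for all $t_*$, we see that $Z$ has a zero in every interval of length $\ell=C/\nu_0$, where $C$ is absolute. Hence $\|Z\|_\infty\leqslant\ell^2\|\ddot Z\|_\infty$. Let $\Lambda=\int_0^\infty\|\nabla_x\Gamma(h,\cdot)\|_\infty dh$. It is finite by Lemma \ref{disp}, and equals $\rho_0$ times a constant depending only on $W$. By \eqref{limiteq}, $|\ddot Z(t)-\ddot Z(t')|\leqslant4\Lambda\|Z\|_\infty$. Since $\dot Z$ is bounded, averaging in $t'$ gives $\|\ddot Z\|_\infty\leqslant4\Lambda\|Z\|_\infty$. We define $\rho_*$ as the value of $\rho_0$ for which $4\Lambda\ell^2=1$. Then $Z\equiv0$.
\\

In both cases the line $vt$ belongs to $\cL$. If $|v|>1$, the surface $\omega=v\cdot\xi$ is regular away from $0$ and meets $\{0<|\xi|<r_0\}$. Then $\int\phi_A(t,vt)\,dt=2\pi\int A\,\delta(\omega-v\cdot\xi)\,d\xi$ is positive for a suitable $A\geqslant0$, which contradicts \eqref{nonrad}. \qed

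\section{A bound on supersonic motion}\label{speed}
We set $p=d-1+2n\geqslant2$ and $q=2p-3$.

\begin{proposition}\label{speedlimit}
For every $\eps>0$ and all $T\geqslant1$, we have $D(T)\lesssim_\eps T^{1-1/p+\eps}$.
\end{proposition}

\subsection{Controlled families of intervals}
Let $J$ be an interval with $u(J)>0$, and let $e=\Delta_J/|\Delta_J|$. For $I\subset J$ define
\[
\psi(I)=\frac{\big|\Delta_I-|I|e\big|^2}{|I|}+\big|e\cdot\Delta_I-|I|\big| .
\]
Then $u(I)\leqslant\psi(I)\lesssim|I|$. We denote by $u^*(I)$ and $\psi^*(I)$ the maxima of $u$ and $\psi$ over the subintervals of $I\cap J$. By convexity $\psi$ is subadditive under subdivision, and so is $\psi^*$.

For $v$ in a bounded set we have $|v-e|^2+|e\cdot v-1|\leqslant C(|v|-1)_++3(1-e\cdot v)$. Let $I\subset J$ be subdivided into intervals $S_j$. Cut each $S_j$ into at most three pieces, one of which realizes $\psi^*(S_j)$, and sum the last inequality over all pieces. This gives
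\begin{equation}\label{partition}
\sum_j\psi^*(S_j)\leqslant C\sum_ju^*(S_j)+3\big(|I|-e\cdot\Delta_I\big).
\end{equation}
The last term is at most $3\psi(I)$, and it is negative if $I=J$. The \emph{measure of the subdivision} is the measure $m$ that puts the mass $\psi^*(S_j)$ at both ends of each $S_j$. By subadditivity,
\begin{equation}\label{measure}
\psi^*(I')\leqslant m(I')\qquad\text{if $I'\cap J\subset I$ and $I'$ contains one of the $S_j$.}
\end{equation}

Write $I^H$ for the closed $H$-neighborhood of $I$. A \emph{$(w,h,L)$-family} is a family $\cF$ of subintervals of $J$, at mutual distances at least $h$, each of which satisfies
\begin{equation}\label{family}
|I|\leqslant h,\qquad u(I)\geqslant w,\qquad\psi^*(I^H)\leqslant Lw\Big(1+\frac Hh\Big)\quad\text{for all }H\geqslant0 .
\end{equation}
The last condition will be checked with the following maximal inequality.

\begin{lemma}\label{maximal}
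Consider intervals $I$ of length at most $h$ at mutual distances at least $h$, and a finite measure $m$ of mass $|m|$. At most $C|m|/\Lambda$ of them satisfy $m(I^{H+h})>\Lambda(1+H/h)$ for some $H\geqslant0$.
\end{lemma}
\begin{proof}
By Vitali's lemma, choose disjoint such neighborhoods $I^{H+h}$ whose triples cover the others. Each triple meets $O(1+H/h)$ of the intervals.
\end{proof}

The next lemma is where radiation enters. It is proved in Section \ref{keyproof}.

\begin{lemma}\label{key}
There are constants $\eta\in(0,1)$ and $N,L_0,C_1\geqslant2$, independent of $J$, with the following property. Let $L\geqslant L_0$ and $L^{21}w\leqslant h'\leqslant h\leqslant w^3$. Let $\cF$ be a $(w,h,L)$-family, each member $I$ of which satisfies
\begin{equation}\label{nospike}
u(I')\leqslant\eta w\qquad\text{for all }I'\subset I^{Nh}\cap J\text{ with }|I'|\leqslant h' .
\end{equation}
Then $\#\cF\leqslant M^{C_1}w^q$, where $M=Lw^3/h'$.
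\end{lemma}

\subsection{A logarithmic gain}
\begin{lemma}\label{loggain}
For every $k$ and all $T\geqslant2$, we have $D(T)\lesssim_kT(\log T)^{-k}$.
\end{lemma}
\begin{proof}
Let $\delta$ be small, $\tau\geqslant\delta^{-2}$ and $D(\tau)\leqslant\delta\tau$. Put $\Lambda=\delta^{-1/64}$ and $T=\tau^{C_2}$, with $C_2$ a large constant. We claim that $D(T)\leqslant\delta T/\Lambda$.

If not, take $J$ with $|J|\leqslant T$ and $u(J)>\delta T/\Lambda$. Let $h=\Lambda^2\tau$ and $w=\delta h/(4\Lambda)$. Subdivide $J$ into at most $2T/h$ intervals of length $h$, the last possibly shorter. Each has $u^*\leqslant2\delta h$, so at least $T/(4\Lambda h)$ of them have $u\geqslant w$. We keep at least half of these, at mutual distances at least $h$. By \eqref{partition} the measure of the subdivision has mass $O(\delta T)$. By \eqref{measure} and Lemma \ref{maximal}, discarding $O(T/(\Lambda^2h))$ intervals leaves a $(w,h,\Lambda^3)$-family with at least $cT/(\Lambda h)$ members.

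Lemma \ref{key} applies with $h'=\tau$. Indeed $\Lambda^{63}w=\tau/4$, $h\leqslant w^3$, and $D(\tau)\leqslant4w/\Lambda\leqslant\eta w$. Since $w\leqslant\tau$ and $M\leqslant\tau^3$, it gives $T\lesssim\tau^{3C_1+q+3}$. This is false for $C_2$ large, and the claim follows.

By Corollary \ref{soft} there is an initial pair $(\delta_0,\tau_0)$ to which the claim applies. Iterating, we get $D(\tau_j)\leqslant\delta_j\tau_j$ with $\tau_j=\tau_0^{C_2^j}$ and $\delta_j=\delta_0^{(65/64)^j}$. Hence $D(T)\lesssim T\exp(-(\log T)^c)$ for some $c>0$.
\end{proof}

\subsection{Passing to the critical scale}
Lemma \ref{key} is efficient when $w$ is close to $h^{1/3}$. The next lemma reduces matters to this case.

\begin{lemma}\label{refine}
Let $T\geqslant2$, and let $\cF$ be a nonempty $(w,h,L)$-family with $L\geqslant1$ and $1\leqslant h\leqslant T$. Suppose that $w\geqslant K^{3/2}h^{1/3}$, where $K/L$ is larger than a fixed constant. Then there is a $(w_1,h_1,CL\log^2T)$-family $\cF_1$ with $1\leqslant h_1\leqslant h$ and
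\[
w_1\#\cF_1\gtrsim\frac{w\,\#\cF}{\log^2T},\qquad\frac{w_1}{h_1}\geqslant\frac w{16h},\qquad
\frac{Kh_1^{1/3}}{CL}\leqslant w_1\leqslant2Kh_1^{1/3}.
\]
\end{lemma}
\begin{proof}
Subdivide each $I\in\cF$ from left to right. Each step $S_j$ is extended until $\psi^*(S_j)$ first reaches $a_j:=K(1+|S_j|)^{1/3}$, or until $I$ ends. There are finitely many steps, since $\psi^*(S)\lesssim|S|$. Let $u_j=u^*(S_j)\leqslant a_j$. In each $I$ we have $\sum u_j\geqslant w$, and the last step has $a_j\leqslant2w$. So \eqref{partition} and $\psi(I)\leqslant Lw$ give
\[
\sum a_j\leqslant C_3L\sum u_j .
\]
Let $U\geqslant w\,\#\cF$ be the sum of the $u_j$ over all steps of all members of $\cF$. Discard the steps with $u_j\leqslant a_j/(4C_3L)$ or $u_j\leqslant w|S_j|/(4h)$; they account for at most $U/2$. The remaining steps have $|S_j|\geqslant1$, because $K/L\lesssim u_j\lesssim|S_j|$.

Sort these steps into $O(\log^2T)$ classes according to $h_1/2<|S_j|\leqslant h_1$ and $w_1\leqslant u_j<2w_1$, with $h_1/h$ and $w_1$ dyadic. Some class contains at least $cU/(w_1\log^2T)$ steps, and its parameters satisfy the stated bounds. Keep every third step of this class, and in each one choose an interval $I_1$ with $u(I_1)=u_j$.

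Let $m$ be the sum of the measures of the subdivisions, together with a mass $Lw$ at both ends of each $I\in\cF$. Then $|m|\lesssim LU$. Let $I_1\subset I$ and $H\geqslant0$. If $I_1^{H+h_1}\subset I$ we use \eqref{measure}. Otherwise $I_1^{H+h_1}$ contains an end of $I$, and we use \eqref{family} for $I$. In both cases
\[
\psi^*(I_1^H)\leqslant m(I_1^{H+h_1})+16Lw_1H/h_1 .
\]
By Lemma \ref{maximal} with $\Lambda=CLw_1\log^2T$, at least half of the intervals $I_1$ form the required family.
\end{proof}

\subsection{Proof of Proposition \ref{speedlimit}}
Fix $a\in(0,1/100)$, let $T$ be large, and put $K=T^a$. We write $A\lessapprox B$ if $A\leqslant(\log T)^{C(a)}B$. We may assume that $D:=D(T)\geqslant T^{1/2}$. Choose $J$ with $|J|\leqslant T$ and $u(J)\geqslant D/2$. By \eqref{partition}, $\{J\}$ is a $(D/2,T,C)$-family. Lemma \ref{refine} then gives a $(w,h,L)$-family $\cF$ with $1\leqslant h\leqslant T$ and
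\begin{equation}\label{state}
L_0\leqslant L\lessapprox1,\qquad w\,\#\cF\gtrapprox D,\qquad\frac wh\gtrapprox\frac DT,\qquad Kh^{1/3}\lessapprox w\leqslant2Kh^{1/3}.
\end{equation}
In particular $h\leqslant w^3$ and $w\geqslant K^{1/2}$. By Lemma \ref{loggain}, $D(L^{21}w)\leqslant\eta w$, and therefore $h>L^{21}w$. Let $h'=\max(K^{-3}h,L^{21}w)$.
\\

\underline{Case 1: at least half of the members of $\cF$ satisfy \eqref{nospike}.} Here $M\leqslant K^7$, so Lemma \ref{key} gives $D\lessapprox K^{7C_1}w^{q+1}$. By \eqref{state}, $w^2\leqslant8K^3h/w\lessapprox K^3T/D$. Since $q+1=2(p-1)$, we obtain $D^p\leqslant K^CT^{p-1}$, with $C$ independent of $a$. This is the desired bound.
\\

\underline{Case 2: at least half of the members violate \eqref{nospike}.} Then $h'=K^{-3}h\geqslant1$, because $D(L^{21}w)\leqslant\eta w$. Keep a fixed proportion of these members, so that the intervals $I^{Nh}$ are at mutual distances at least $h$. In each $I^{Nh}$ choose an interval $I'$ that violates \eqref{nospike}. The $I'$ form an $(\eta w,h',(N+1)L/\eta)$-family, and $\eta w\gtrapprox K^2(h')^{1/3}$. Lemma \ref{refine} yields a new family satisfying \eqref{state}, whose length parameter is at most $K^{-3}h$.
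\\

Case 2 can occur at most $1/a$ times, so the logarithmic losses remain admissible and we end in Case 1. \qed

\section{Proof of Lemma \ref{key}}\label{keyproof}
\subsection{Preparation of the proof}
A \emph{packet} of frequency $r\leqslant r_0/3$, aperture $\alpha\in[r,1]$, unit axis $\theta$ and center $(s,x_0)$ is a free wave
\[
\phi(t,x)=\int\chi(\gamma)\,e^{i((t-s)\omega(\xi)-(x-x_0)\cdot\xi)}\,d\gamma,\qquad\xi=r(\gamma_1\theta+\alpha\gamma'),\quad\gamma'\in\theta^\perp .
\]
Here $\chi$ is one of two fixed smooth functions, chosen below, supported in $\{1/2\leqslant\gamma_1\leqslant2,\ |\gamma'|\leqslant2\}$. As a function of $\xi$, the amplitude is $A=r^{-d}\alpha^{1-d}\chi(\gamma)$. It satisfies $\|A\|_2^2+\|\check A\|_1\lesssim r^{1-2d}$, so Lemma \ref{disp} gives
\begin{equation}\label{packetdecay}
|\phi(t,x)|\lesssim\big(r^3|t-s|\big)^{-d/2}.
\end{equation}
Let $\cT(\phi)=\int_0^\infty\phi(t,X(t))\,dt$.

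\begin{lemma}\label{bessel}
Let $\phi_j$ be packets of the same frequency $r$, centered at times $s_j$ that are $r^{-3}$-separated. Then $\sum_j|r^3\cT(\phi_j)|^2\lesssim r^{-q}$.
\end{lemma}
\begin{proof}
By \eqref{radiation}, $\cT(\phi_j)$ is the pairing of $A_je^{-i(s_j\omega-x_j\cdot\xi)}$ with $i(z_+-z_0)/g$. The squared $L^2$ norm of the latter on $\{r/2\leqslant|\xi|\leqslant3r\}$ is $O(r^{-2-4n})$. By Lemma \ref{disp}, the Gram matrix of the former functions has entries $O(r^{1-2d}\langle r^3(s_i-s_j)\rangle^{-d/2})$. Schur's test bounds its norm by $Cr^{1-2d}$, and $6+(1-2d)-(2+4n)=-q$.
\end{proof}

We will choose $\eta$ and $N$ first, and then $L_0$. Implicit constants below are independent of $\eta,N,L,w,h,h'$. Put
\[
\lambda=\frac wh,\qquad\vartheta^2=\frac{L^{20}w}{h'},\qquad H=M^3w^3,\qquad R=M^{500}w^3,
\]
and let $r_*$ be a dyadic number comparable to $M^{-47}/w$. The hypotheses give
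\begin{equation}\label{params}
w^{-2}\leqslant\lambda,\qquad L^{20}\lambda\leqslant\vartheta^2\leqslant L^{-1},\qquad(w\vartheta)^2=L^{19}M,\qquad L\leqslant\frac{Lw^3}h\leqslant M .
\end{equation}

Call a time $s$ \emph{active} if some packet centered at time $s$, of dyadic frequency $r\in[r_*,L^3/w]$, has $|r^3\cT(\phi)|\geqslant M^{-500}$. By Lemma \ref{bessel}, the active times are covered by $M^Cw^q$ intervals of length $M^Cw^3$. So at most $M^{C_1}w^q$ members of $\cF$ lie within distance $H$ of an active time, or within distance $R$ of an end of $J$. We show that $\cF$ has no other member.

Suppose that $I$ is one. Translate time and space so that $I=[0,t_1]$ and $X(0)=0$. Then $[-R,R]\subset J$, and no time in $[-H,H]$ is active. By \eqref{packetdecay}, every packet centered at a time in $[-H,H]$, of dyadic frequency $r\in[r_*,L^3/w]$, satisfies
\begin{equation}\label{quiet}
\Big|\int_{-R}^R\phi(t,X(t))\,dt\Big|\lesssim M^{-500}r_*^{-3}+r_*^{-9/2}R^{-1/2}\lesssim M^{-30}w^3 .
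\end{equation}
Let $\ell(s)=Lw(1+|s|/h)$. For $s,t\in[-R,R]$, \eqref{family} says that
\begin{equation}\label{env}
X(t)-X(s)=(t-s+y)e+x,\qquad x\perp e,\qquad|y|\leqslant\ell,\qquad|x|^2\leqslant\ell\,|t-s|,
\end{equation}
with $\ell=\ell(s)+L\lambda|t-s|$.

\subsection{The trajectory is almost straight}
Define $E(s)=\eta w$ for $|s|\leqslant Nh/2$, and $E(s)=\ell(s)$ otherwise.

\begin{lemma}\label{straight}
There is $v\in\R^d$ such that $Z(s)=X(s)-vs$ satisfies $|e\cdot Z(s)|+\vartheta|Z(s)|\lesssim E(s)$ for $|s|\leqslant H$.
\end{lemma}
\begin{proof}
Let $\theta=e\cos\vartheta\pm e'\sin\vartheta$, where $e'$ belongs to an orthonormal basis of $e^\perp$, and let $f(t)=t-\theta\cdot X(t)$. By taking sums and differences over the two signs, it suffices to show that $f(s)$ is a linear function of $s$ up to $O(E(s))$.

From \eqref{env} and \eqref{params}, for $s,t\in[-R,R]$,
\begin{gather}
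\tfrac15\vartheta^2|t-s|-3\ell(s)\leqslant\operatorname{sgn}(t-s)\big(f(t)-f(s)\big)\leqslant\vartheta^2|t-s|+3\ell(s),\label{mono}\\
\big|\big(X(t)-X(s)\big)_{\theta^\perp}\big|\lesssim\vartheta|t-s|+\ell(s)/\vartheta .\label{transv}
\end{gather}
We will show that the distribution function
\[
\cN(\sigma)=\big|\{t\in[-R,R]:f(t)\leqslant\sigma\}\big|
\]
is almost affine. Fix $|s|\leqslant H$. Put $\ell_1=\ell(s)/L^2$, so that $w/L\leqslant\ell_1\leqslant E(s)$. Let $r(s)$ be the dyadic number in $(L^4/(2\ell(s)),L^4/\ell(s)]$. Consider $\sigma$ with $|\sigma-f(s)|\leqslant6\ell(s)$.
\\

\underline{Intermediate frequencies.} Let $r$ be dyadic, with $r_*<r\leqslant r(s)$. Then $r\leqslant L^3/w\leqslant\vartheta/L$. The Fourier transform of $\varphi-\varphi_{1/2}$ is supported in $\{1/2\leqslant|\gamma_1|\leqslant2\}$, so there is a fixed $\chi_1\in C_c^\infty$, supported in $[1/2,2]$, such that
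\[
\cN*(\varphi_r-\varphi_{r/2})(\sigma)=\Re\int_{-R}^R\int\chi_1(\gamma_1)\,e^{ir\gamma_1(f(t)-\sigma)}\,d\gamma_1\,dt .
\]
Take the packet of frequency $r$, aperture $r$, axis $\theta$ and center $(s,X(s)+(f(s)-\sigma)\theta)$, with $\chi=\chi_1(\gamma_1)\chi_2(\gamma')$, where $\chi_2$ is a bump function of integral $1$. Its phase at $(t,X(t))$ is
\[
r\gamma_1\big(f(t)-\sigma\big)+\Big[(t-s)r^3\Omega_0(\gamma)-r^2\gamma'\cdot\big(X(t)-X(s)\big)\Big],
\]
where $\Omega_0=(\omega(\xi)-r\gamma_1)/r^3$ is bounded with all its derivatives.

Let $T_r=(r^{-1}+\ell(s))/\vartheta^2$. By \eqref{transv}, the bracket and its derivatives in $\gamma$ are $O(r^2\vartheta(T_r+|t-s|))$. For $|t-s|\geqslant CT_r$, \eqref{mono} gives $r|f(t)-\sigma|\gtrsim r\vartheta^2|t-s|\geqslant|t-s|/T_r$, whereas the $\gamma_1$-derivatives of the bracket are $O(r^3|t-s|)$, which is much smaller. By Lemma \ref{nonstat} in the variable $\gamma_1$, deleting the bracket changes $\phi(t,X(t))$ by $O(r^2\vartheta T_r\langle(t-s)/T_r\rangle^{-2})$. The integral of this error is $O(r^2\vartheta T_r^2)=O(L^8\vartheta^{-3})$. Summing over the $O(\log M)$ values of $r$, and using \eqref{quiet} and \eqref{params}, we get
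\[
\big|\cN*(\varphi_{r(s)}-\varphi_{r_*})(\sigma)\big|\lesssim\big(M^{-30}w^3+L^8\vartheta^{-3}\big)\log M\lesssim\ell_1\vartheta^{-2}.
\]

\underline{Low frequencies.} By \eqref{mono} with $s=0$, the first two derivatives of $\cN*\varphi_{r_*}$ are $O(\vartheta^{-2})$ and $O(r_*\vartheta^{-2})$ on $[-1/r_*,1/r_*]$. Our $\sigma$ satisfies $|\sigma|\lesssim\vartheta^2H\leqslant M^{23}w$. Hence
\[
\cN*\varphi_{r_*}(\sigma)=b_1\sigma+b_0+O(\ell_1\vartheta^{-2}),
\]
where $b_0$ and $b_1=O(\vartheta^{-2})$ do not depend on $s$.
\\

\underline{High frequencies.} Let $\varpi\geqslant0$ be an even bump function of integral $1$, supported in $[-\ell_1,\ell_1]$, with $\varpi\lesssim1/\ell_1$. Let $G$ be its primitive vanishing at $-\infty$. Since $r(s)\ell_1\sim L^2$, the function $\Xi=G-G*\varphi_{r(s)}$ satisfies $|\Xi(x)|\lesssim L^{-2}\langle x/\ell_1\rangle^{-2}$. By \eqref{mono},
\[
\big|\cN*\varpi(\sigma)-\cN*\varpi*\varphi_{r(s)}(\sigma)\big|=\Big|\int_{-R}^R\Xi(\sigma-f(t))\,dt\Big|\lesssim L^{-2}\ell(s)\vartheta^{-2}=\ell_1\vartheta^{-2}.
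\]
The three estimates together give
\begin{equation}\label{affine}
\cN*\varpi(\sigma)=b_1\sigma+b_0+O(\ell_1\vartheta^{-2})\qquad\text{for }|\sigma-f(s)|\leqslant5\ell(s).
\end{equation}

Next, $f$ is almost increasing:
\[
\operatorname{sgn}(t-s)\big(f(t)-f(s)\big)>-4E(s)\qquad\text{for }|t|\leqslant R .
\]
For $|s|>Nh/2$ this follows from \eqref{mono}. For $|s|\leqslant Nh/2$ it follows from \eqref{nospike} if $|t-s|\leqslant h'$. If $|t-s|\geqslant h'$ it follows from \eqref{mono}, because $\vartheta^2h'=L^{20}w$. As $\cN$ is nondecreasing, we deduce that
\[
\cN*\varpi\big(f(s)-5E(s)\big)\leqslant s+R\leqslant\cN*\varpi\big(f(s)+5E(s)\big).
\]
Insert \eqref{affine} and subtract the case $s=0$. This gives $|s-b_1f(s)|\lesssim E(s)\vartheta^{-2}$. Taking $s=h$ shows that $b_1\sim\vartheta^{-2}$. Hence $f(s)=s/b_1+O(E(s))$.
\end{proof}

\subsection{End of the proof of Lemma \ref{key}}
Comparing Lemma \ref{straight} with \eqref{env} at time $h$, we find $|e\cdot v-1|+|v-e|^2\lesssim L\lambda$. So $\theta=v/|v|$ satisfies $|\theta-e|\leqslant\vartheta$, and
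\begin{equation}\label{newframe}
|\theta\cdot Z(t)|+\vartheta|Z(t)|\lesssim E(t),\qquad|t|\leqslant H .
\end{equation}
Let $\lambda_1=|v|-1\lesssim L\lambda$. By \eqref{nospike} we have $t_1>h'$, hence
\[
w\leqslant u(I)\leqslant\lambda_1t_1+\theta\cdot Z(t_1)+\frac{|Z(t_1)|^2}{2|v|t_1}\leqslant\lambda_1t_1+C\eta w .
\]
For $\eta$ small this gives $\lambda_1\geqslant\lambda/2$. The line $vt$ is therefore supersonic, and we now detect its Cherenkov radiation.

Take the packet with center $(0,0)$, axis $\theta$, aperture $\alpha=\sqrt{\lambda_1}\leqslant\vartheta$, and dyadic frequency $r\in[c_0/w,2c_0/w]$. Here $c_0$ is a small absolute constant; note that $r^2\leqslant8c_0^2\lambda_1$. We choose $\chi\geqslant0$ supported in $\{1\leqslant|\gamma'|\leqslant2\}$, and positive where $\gamma_1=1$ and $|\gamma'|=\sqrt2$. Let $T_1=1/(r\lambda_1)$, so that $w^3/M\lesssim T_1\lesssim h$. The phase at $(t,X(t))$ is
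\[
\frac t{T_1}\,\Omega_1(\gamma)-Z(t)\cdot\xi,\qquad\Omega_1=\frac{|\gamma'|^2}{2\gamma_1}-\gamma_1+O(c_0^2+\lambda_1),
\]
where the error is measured with any fixed number of derivatives. For $c_0$ small and $L_0$ large, $|\nabla_{\gamma'}\Omega_1|\gtrsim1$ on the support of $\chi$, and
\[
\int_\R\phi(t,vt)\,dt=2\pi T_1\int\chi\,\delta(\Omega_1)\,d\gamma\gtrsim T_1 .
\]

By \eqref{newframe}, $Z(t)\cdot\xi$ and its derivatives in $\gamma$ are $O(\eta)$ for $|t|\leqslant Nh/2$. For $Nh/2\leqslant|t|\leqslant H$, its gradient in $\gamma'$ is $O(r\alpha L\lambda|t|/\vartheta)=O(L^{-9}|t|/T_1)$. We apply Lemma \ref{nonstat} in the variables $\gamma'$. It shows that $\phi(t,vt)$ is $O(\langle t/T_1\rangle^{-2})$, and that the same holds for $\phi(t,X(t))$ when $|t|\leqslant H$. It also shows that their difference is $O(\eta\langle t/T_1\rangle^{-2})$ when $|t|\leqslant Nh/2$. By \eqref{packetdecay}, the times $|t|\geqslant H$ contribute $O(M^{-3/2}w^3)$ to the integral of $\phi(t,X(t))$. Therefore
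\[
\Big|\int_{-R}^R\phi(t,X(t))\,dt\Big|\geqslant T_1\Big(c-C\eta-\frac CN-\frac{C}{\sqrt M}\Big)\gtrsim\frac{w^3}M,
\]
once $\eta$ is small and $N$, $L_0$ are large. This contradicts \eqref{quiet}. \qed

\section{Convergence of the velocity and scattering of the field}\label{scattering}
Let $\mathcal K=\phi_{|g|^2}$.

\begin{lemma}\label{kernel}
There is $c>0$ such that $|\mathcal K(h,x)|\lesssim\langle h\rangle^{-2-c}$ for $h\geqslant0$ and $|x|\leqslant h+D(h)$.
\end{lemma}
\begin{proof}
Let $h$ be large and $\rho=h^{-1/(2p)+\eps}$, with $\eps$ small. Decompose dyadically, $|\xi|\sim r$. By Proposition \ref{speedlimit}, $|x|\leqslant h+o(h\rho^2)$. So for $r\geqslant\rho$ the radial derivative of the phase is at least $chr^2$ if $r\leqslant1$, and at least $chr$ if $r\geqslant1$. Each radial integration by parts gains a factor $(h\rho^3)^{-1}\leqslant h^{-1/4}$, and these frequencies contribute $O(h^{-3})$. By Lemma \ref{disp}, the frequencies $r\leqslant\rho$ contribute $O(\rho^{2+4n+(d-2)/2}h^{-d/2})$. This suffices if $d\geqslant4$. If $d=3$ it suffices because $(5/2+4n)/(2p)\geqslant5/8>1/2$.
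\end{proof}

\begin{lemma}\label{strong}
Let $|v|\leqslant1$ and $T_j\to\infty$, and suppose that $X_{T_j}(t)\to vt$ locally uniformly. Then $\zeta(T_j)\to S_v$ in $L^2$.
\end{lemma}
\begin{proof}
Test \eqref{zeta} against functions in $C_c^\infty(\R^d\setminus\{0\})$. Dominated convergence shows that $\zeta(T_j)$ converges weakly to $i\int_0^\infty ge^{ih(\omega-v\cdot\xi)}dh=S_v$. For the norms we write
\begin{align*}
\|\zeta(T)\|_2^2&=\big\langle z_+-z_0,\ z_+-\tilde z(T)\big\rangle-\big\langle\tilde z(T)-z_0,\ z_+-\tilde z(T)\big\rangle\\
&=o(1)-\int_{-T}^0\int_0^\infty\mathcal K\big(t-s,X_T(t)-X_T(s)\big)\,dt\,ds ,
\end{align*}
where the $L^2$ product is antilinear in its first argument. By Lemma \ref{kernel} and dominated convergence, $\|\zeta(T_j)\|_2^2$ tends to
\[
-\int_0^\infty h\,\mathcal K(h,vh)\,dh=-\lim_{\eps\to0^+}\int\frac{|g|^2\,d\xi}{\big(\eps-i(\omega-v\cdot\xi)\big)^2}=\|S_v\|_2^2 .
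\]
Weak convergence and convergence of the norms imply strong convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{soft} there are $|v|\leqslant1$ and $T_j\to\infty$ such that $X_{T_j}(t)\to vt$ in $C^1_{\rm loc}$. Thus $P(T_j)\to v$, and $\zeta(T_j)\to S_v$ by Lemma \ref{strong}. Let $\kappa_v=1-v\cdot\xi/\omega\in[0,2]$. Completing the square in $\mathcal H-v\cdot\Pi$ shows that
\[
|P(t)-v|^2+\int\kappa_v\,\big|\zeta(t)-S_v+e^{i(X(t)\cdot\xi-t\omega)}z_+\big|^2\,d\xi
\]
is constant. We expand the square. The product of $\zeta(t)$ with the last term tends to $0$, since $\tilde z(t)-z_+\rightharpoonup0$. The product of $S_v$ with the last term tends to $0$ by Lemma \ref{disp}. Hence
\[
|P(t)-v|^2+\int\kappa_v|\zeta(t)-S_v|^2\,d\xi
\]
has a limit as $t\to\infty$. Along $T_j$ this limit is $0$. So $P(t)\to v=:P_\infty$, and Lemma \ref{strong} now applies to every sequence of times tending to infinity. Thus $\zeta(t)\to S_v$ in $L^2$. This is \eqref{conclE}, with $\beta_+$ corresponding to $z_+$.

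For \eqref{conclinf} we use Duhamel's formula
\[
e^{iX(t)\cdot\xi}\big(z(t)-e^{-it\omega}z_0\big)=-i\int_0^tg\,e^{-i(h\omega+X_t(-h)\cdot\xi)}\,dh .
\]
To return to $\beta$, we divide by $\langle\xi\rangle$ or by $|\xi|$, invert the Fourier transform, and take the real or the imaginary part. Lemma \ref{disp} applies to $g/\langle\xi\rangle$ and $g/|\xi|$, so the integrand is then $O(\langle h\rangle^{-d/2})$ in $L^\infty_x$. For fixed $h$ it converges in $L^\infty_x$, since $X_t(-h)\to-vh$. By dominated convergence, the integral converges in $L^\infty$ to the function corresponding to $-i\int_0^\infty ge^{-ih(\omega-v\cdot\xi)}dh=S_v$, which is $\beta_v$.
\end{proof}

\section{A periodic solution}
\begin{proof}[Proof of Proposition \ref{counter}]
Let $\widehat W(\xi)=e^{-B|\xi|^2}\sin(\pi\omega)/\omega$, with $B$ large. This is a smooth function of $\omega^2=|\xi|^2+|\xi|^4$ times a Gaussian, and it is Schwartz. It vanishes exactly where $\omega$ is a positive integer. Define $g$ as before, with $n=0$.

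Let $X(t)=R(\cos t,\sin t,0,\dots,0)$, and expand $e^{-iX(t)\cdot\xi}=\sum_{j\in\mathbb Z}c_j(\xi)e^{-ijt}$. The functions $g/(\omega-j)$ are bounded by a Gaussian, uniformly in $j$, and $\sum|c_j|\leqslant e^{CR|\xi|}$. Hence
\[
z(t)=-\sum_j\frac{g\,c_j}{\omega-j}\,e^{-ijt}
\]
is a periodic $L^2$ solution of the field equation in \eqref{systembis}, which rotates rigidly with the particle.

Let $F(t)$ be the force given by \eqref{systembis}. By reflection symmetry it lies in the plane of the circle. The quantity $-\dot X\cdot F$ is the time derivative of the last two terms of $\mathcal H$, which are constant by rotation invariance. So $F(t)=-\rho_0\Phi(R)X(t)$ for a real function $\Phi$ independent of $\rho_0$. As $R\to0$,
\[
z=-g\Big(\frac1\omega-i\,\frac{\xi\cdot(\omega X+i\dot X)}{\omega^2-1}\Big)+O(R^2),\qquad\text{so that}\qquad
\rho_0\Phi(R)\to\frac1d\int\frac{|\xi|^2|g|^2}{\omega^2(1-\omega^2)}\,d\xi .
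\]
For $B$ large the region $\omega<1$ dominates, and the limit is positive. Fix a small $R$ with $\Phi(R)>0$ and take $\rho_0=1/\Phi(R)$. Then $F=-X=\ddot X$, so $(X,z)$ solves \eqref{systembis}.
\end{proof}

\appendix
\section{Some auxiliary lemmas}
The stationary phase estimate of S. Gustafson, K. Nakanishi and T.-P. Tsai \cite[Theorem 2.2]{GNT}, applied to $\omega$, says that for a fixed $\chi\in C_c^\infty(0,\infty)$ and all $r>0$,
\[
\sup_x\Big|\int\chi(|\xi|/r)\,e^{i(t\omega-x\cdot\xi)}\,d\xi\Big|\lesssim\min(1,r)^{(d-2)/2}\,|t|^{-d/2}.
\]

\begin{lemma}\label{disp}
Let $d\geqslant3$.
\begin{enumerate}
\item If $A$ is supported where $|\xi|\sim r$, then $\|\phi_A(t)\|_\infty\lesssim\min(1,r)^{(d-2)/2}|t|^{-d/2}\|\check A\|_1$.
\item If $|\partial^\alpha A(\xi)|\lesssim_{\alpha,k}|\xi|^{-|\alpha|}\langle\xi\rangle^{-k}$ for all $\alpha$ and $k$, then $\|\phi_A(t)\|_\infty\lesssim\langle t\rangle^{-d/2}$.
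\item If $A\in L^1$, then $\|\phi_A(t)\|_\infty\to0$ as $|t|\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows from Young's inequality, the second by dyadic summation, and the third by density.
\end{proof}

\begin{lemma}\label{nonstat}
Let $\chi\in C_c^\infty$, let $\Phi_0,\Phi_1$ be smooth real phases, and put $\Phi_\kappa=(1-\kappa)\Phi_0+\kappa\Phi_1$. Suppose that for all $\kappa\in[0,1]$, on the support of $\chi$, we have $|\nabla\Phi_\kappa|\gtrsim\Lambda\geqslant1$, and that the derivatives of $\Phi_\kappa$ of orders $2$ to $4$ are $O(\Lambda)$. Then
\[
\Big|\int\chi e^{i\Phi_\kappa}\Big|\lesssim\Lambda^{-3},\qquad
\Big|\int\chi\big(e^{i\Phi_1}-e^{i\Phi_0}\big)\Big|\lesssim\Lambda^{-3}\|\Phi_1-\Phi_0\|_{C^3}.
\]
With $\Lambda=1$, both bounds hold without any assumption on the phases.
\end{lemma}
\begin{proof}
Integrate by parts three times in $\int\chi e^{i\Phi_\kappa}$ and in its derivative with respect to $\kappa$.
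\end{proof}

\begin{lemma}\label{holo}
Let $F$ be holomorphic in $\{|\lambda|<\rho,\ \Re\lambda\neq0\}$, with $|F|\leqslant1/|\Re\lambda|$. Suppose that its two distributional boundary values on the imaginary axis agree away from $0$. Then $\lambda F$ extends holomorphically to $\{|\lambda|<\rho\}$, and it is bounded by an absolute constant on $\{|\lambda|<\rho/2\}$.
\end{lemma}
\begin{proof}
By the one-variable edge-of-the-wedge theorem, $F$ extends to the punctured disc. Averaging the subharmonic function $\log|F|$ over the disc of center $\lambda$ and radius $|\lambda|/2$ gives $|F(\lambda)|\leqslant C/|\lambda|$ for $0<|\lambda|<\rho/2$. So $\lambda F$ has a removable singularity at $0$.
\end{proof}

\end{document}
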